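\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,framed}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Li}{\mathrm{Li}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\MT}{\mathcal{MT}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fk}{\mathfrak{k}}

\title{The exceptional points of the multiple polylogarithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
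\maketitle

\begin{abstract}
The multiple polylogarithms $\Li_{k_1,\dots,k_d}(z)$ are linearly independent functions of $z$, but their values at an algebraic point may satisfy linear relations. We determine all the points where this happens for the motivic values. There are eleven: $-1$, $2$, $\frac12$, the two primitive sixth roots of unity, and six points attached to the golden ratio.

If twelve more points are removed, the values of weight at least two indexed by Lyndon words are algebraically independent over the multiple zeta values, $2\pi i$ and the logarithms of algebraic numbers. This second list is also sharp. Under Grothendieck's period conjecture, both statements hold for the complex values.

\medskip
\noindent\texttt{Key words}: \textit{Periods, multiple polylogarithms, mixed Tate motives, motivic fundamental group, regulators, Galois descent.}
\end{abstract}

\section{Introduction}

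\subsection{Motivation}

\paragraph{Periods in a family.}
A period is an integral of an algebraic form over an algebraic domain. When it depends on a parameter, the relations between the resulting functions are governed by monodromy. At special algebraic values of the parameter new relations appear, and it is a basic problem of transcendence theory to find this \emph{exceptional set}.

Grothendieck's period conjecture predicts that all relations between periods hold already between their motivic versions. It does not say what the motivic relations are, and so it does not say which parameters are exceptional. We answer this question for the iterated integrals on $X=\mathbb{P}^1\setminus\{0,1,\infty\}$.

\paragraph{Multiple polylogarithms.}
For an index $\mathbf{k}=(k_1,\dots,k_d)$ of positive integers, let
\begin{framed}
\begin{equation}
\Li_{\mathbf{k}}(z)=\sum_{0<n_1<\dots<n_d}\frac{z^{n_d}}{n_1^{k_1}\cdots n_d^{k_d}},\qquad \Li_{\emptyset}(z)=1 .
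\end{equation}
\end{framed}
\noindent
These functions are continued analytically along a path in $X(\C)$. There are $2^{n-1}$ indices of \emph{weight} $k_1+\dots+k_d=n\ge 1$, and the functions are linearly independent. The problem is:
\begin{center}
\emph{At which algebraic points $z\ne 0,1$ are the values $\Li_{\mathbf{k}}(z)$ linearly dependent?}
\end{center}

\noindent\texttt{What is known:}
\begin{itemize}
\item[$\cdot$] Pad\'e approximation proves independence, up to a given weight, at points very close to $0$ in terms of that weight \cite{So}.
\item[$\cdot$] Many relations hold at $-1$ and $\frac12$ \cite{BBBL}. Deligne \cite{De} described the motivic values at the roots of unity of order $2,3,4,6,8$. Glanois \cite{Gl} reproved these results with the coaction and refined them by Galois descents.
\item[$\cdot$] At the golden ratio, relations go back to Landen. Broadhurst \cite{Bro} found many more and conjectured their number.
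\item[$\cdot$] If $z$ and $1-z$ are multiplicatively independent, Kummer theory makes the Galois group as large as possible. See \cite{Ho} for a pro-$\ell$ version, and \cite{Wo} for Galois actions on torsors of paths.
\end{itemize}
There remain the infinitely many $z$ for which some $z^a(1-z)^b$, with $(a,b)\neq(0,0)$, is a root of unity. At such a point, the Lie algebra that the Galois action has to fill is no longer generated in weight one. It needs a new generator in every weight, so there are a priori infinitely many conditions on $z$. We show that, away from the roots of unity and their transforms, only the weights two and three matter, and we decide those two.

\subsection{Contents}

We work with the motivic values $\Li^{\fm}_{\mathbf{k}}(z)$. The paper is organized as follows.
\begin{description}
\item[Section 2] recalls the motivic tools and reduces independence to the surjectivity of a cocycle.
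\item[Section 3] states the results and what they leave open.
\item[Section 4] treats the non-cyclotomic points. A combination of trilogarithms is monotone along a lemniscate, which settles weight three. The derivation dual to $\zeta(3)$ then raises the weight by steps of three.
\item[Section 5] treats the roots of unity. The orders $3$ and $4$ need a $p$-adic argument.
\item[Section 6] treats the exceptional points and ends the proofs.
\end{description}

\section{Background}

\subsection{Motives and periods}

Let $K\subset\C$ be a number field with $r_1$ real and $r_2$ complex places, and let $R$ be a ring of $S$-integers of $K$. The category $\MT(R)$ of mixed Tate motives over $R$ has Galois group $\mathbb{G}_m\ltimes U$ for the canonical fiber functor. The graded Lie algebra $\fu=\fu(R)=\bigoplus_{n\ge1}\fu_n$ of $U$ is free, with $g_n$ generators in weight $n$, where \cite[\S\S1--2]{DG}
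\[
\fu_1=\mathrm{Hom}(R^{\times},\Q),\qquad
g_n=r_2\ \ (n\text{ even}),\qquad g_n=r_1+r_2\ \ (n\ge3\text{ odd}).
\]
Put $\cL_n=\cL_n(R)=\fu_n^{\vee}$.

The graded ring $\cH=\cH(R)$ of effective motivic periods is non-canonically isomorphic to $\mathcal{O}(U)\otimes\Q[(2\pi i)^{\fm}]$ \cite[\S2]{Br2}. So it is a polynomial ring. Its space of indecomposables is $\cL_n$ in weight $n\ge2$, while $\cH_1$ is spanned by $(2\pi i)^{\fm}$ and the motivic logarithms of units of $R$. Moreover,
\begin{equation}\label{hilb}
\sum_n \dim\cH_n\,t^n=\frac{1}{(1-t)\left(1-\sum_n g_nt^n\right)} .
\end{equation}
There is a period homomorphism $\cH\to\C$. The map $\cH(R)\to\cH(R')$ is injective for $R\subset R'$, so we may enlarge $R$ at will. We use the following property of graded polynomial rings:
\begin{equation}\label{indec}
\text{\parbox{0.8\linewidth}{\emph{Homogeneous elements of positive weight which are linearly independent modulo products are algebraically independent.}}}
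\end{equation}

\subsection{Motivic iterated integrals}

Let $z\neq0,1$ be algebraic. We always choose $R$ such that $z,1-z\in R^{\times}$. The motivic fundamental groupoid of $X$, based at $z$ and at the usual tangential base points at $0$ and $1$, is then defined in $\MT(R)$ \cite[\S\S3--4]{DG}.

Fix any path from $0$ to $z$. Let the letters $e_0,e_1$ correspond to $\frac{dt}{t},\frac{dt}{t-1}$, words being read from the start of the path. Each word $w$ of length $n$ has a motivic iterated integral $I^{\fm}(w)\in\cH_n$, and $I^{\fm}$ is a homomorphism for the shuffle product. By definition,
\[
\Li^{\fm}_{\mathbf{k}}(z)=(-1)^d\,I^{\fm}\bigl(e_1e_0^{k_1-1}\cdots e_1e_0^{k_d-1}\bigr).
\]
Classes in $\cL_n$ are written with the exponent $\fl$, as in $\Li_n^{\fl}(z)$ or $\zeta^{\fl}(n)$.

Let $\ff=\bigoplus\ff_n$ be the free Lie algebra over $\Q$ on $e_0,e_1$, and let $\langle u,w\rangle$ denote the coefficient of the word $w$ in $u\in\ff$. Order the letters by $e_1<e_0$. We use three standard facts \cite{Re}.
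\begin{itemize}
\item[$\cdot$] The Lyndon words of length $n$ give a basis of $\ff_n^{\vee}$.
\item[$\cdot$] The words not beginning with $e_0$ span a shuffle algebra, which is the polynomial algebra on the Lyndon words other than $e_0$.
\item[$\cdot$] (Lazard elimination.) For $v\in\ff_1\setminus\Q e_0$, the ideal $\fa(v)=\Q v\oplus\ff_{\ge2}$ is the free Lie algebra on the $(\ad e_0)^{n-1}v$, $n\ge1$.
\end{itemize}
We call \emph{Lyndon values} at $z$ the $I^{\fm}(w)$, for $w$ a Lyndon word of length at least $2$. Up to sign, the first three are $\Li^{\fm}_2(z)$, $\Li^{\fm}_3(z)$ and $\Li^{\fm}_{1,2}(z)$.

\subsection{Derivations}

An element $\sigma\in\fu_n$ sends the canonical de Rham path from $0$ to $z$ to an element $h_z(\sigma)\in\ff_n$, and the one from $0$ to $1$ to an element $\varphi(\sigma)\in\ff_n$. With a suitable sign for the duality between $\cL_n$ and $\fu_n$, the class of $I^{\fm}(w)$ in $\cL_n$ is the linear form
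\begin{equation}\label{class}
\sigma\longmapsto\langle h_z(\sigma),w\rangle .
\end{equation}
It does not depend on the chosen path.

The Galois action respects the composition of paths and the local monodromies \cite[\S5]{DG}. Hence $\sigma$ acts on the loops at $0$ by the derivation
\[
D_\sigma(e_0)=0,\qquad D_\sigma(e_1)=[\varphi(\sigma),e_1],
\]
and on the paths from $0$ to $z$ by $F\mapsto D_\sigma F+F\,h_z(\sigma)$. Taking commutators gives the dual form of the motivic coaction:
\begin{framed}
\begin{equation}\label{cocycle}
h_z([\sigma,\tau])=D_\sigma h_z(\tau)-D_\tau h_z(\sigma)-[h_z(\sigma),h_z(\tau)].
\end{equation}
\end{framed}
\noindent
The same formula holds with $\varphi$ in place of $h_z$. In small weights, using $\zeta^{\fm}(1,2)=\zeta^{\fm}(3)$,
\begin{align}
h_z(\tau)&=\tau(z)\,e_0+\tau(1-z)\,e_1 &&(\tau\in\fu_1),\label{wt1}\\
\varphi(\sigma)&=-\zeta^{\fl}(3)(\sigma)\,\bigl[e_0+e_1,[e_0,e_1]\bigr] &&(\sigma\in\fu_3).\label{wt3}
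\end{align}

\paragraph{Symmetries.}
The maps $t\mapsto1-t$ and $t\mapsto t/(t-1)$ generate an action of $\mathfrak{S}_3$ on $X$. The word \emph{orbit} refers to this action. Let $s$ be the automorphism of $\ff$ which exchanges $e_0$ and $e_1$. Let $s'$ be the one which fixes $e_0$ and sends $e_1$ to $-e_0-e_1$. Functoriality and the composition of paths give\footnote{The second map changes the tangent vector at $0$ by a sign. This has no effect, because the Kummer class of $-1$ is zero.}
\begin{equation}\label{sym}
h_{1-z}=s\circ(h_z-\varphi),\qquad h_{z/(z-1)}=s'\circ h_z .
\end{equation}

\paragraph{Descent to $\Z$.}
Let $\fn$ be the kernel of the surjection $\fu(R)\to\fu(\Z)$. It is an ideal, it contains $\fu_1$ and $\fu_2$, and $\varphi$ vanishes on it. The annihilator of $\fn_n$ in $\cL_n$ is $\cL_n(\Z)$. Put
\[
\fk(z)=h_z(\fn)\subset\ff .
\]
We say that $z$ is \emph{full} if $\fk(z)\supset\ff_{\ge2}$ for every choice of $R$.

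\begin{lemm}\label{stable}
The space $\fk(z)$ is a graded Lie subalgebra of $\ff$, stable under $D_\sigma-\ad h_z(\sigma)$ for all $\sigma\in\fu$. If $z$ is full, so is every point of its orbit.
\end{lemm}
\begin{proof}
For $\tau\in\fn$ we have $D_\tau=0$ and $[\sigma,\tau]\in\fn$, so \eqref{cocycle} gives the stability. Taking $\sigma\in\fn$ too shows that $\fk(z)$ is a subalgebra. By \eqref{sym}, $\fk(1-z)=s\,\fk(z)$ and $\fk(z/(z-1))=s'\,\fk(z)$.
\end{proof}

Let $\mathcal{C}$ be the $\Q$-algebra generated by the motivic multiple zeta values, by $(2\pi i)^{\fm}$, and by the motivic logarithms of all nonzero algebraic numbers.

\begin{lemm}\label{crit}
\begin{itemize}
\item[$(i)$] If $h_z(\fu)\supset\ff_{\ge2}$, the $\Li^{\fm}_{\mathbf{k}}(z)$ are linearly independent over $\Q$.
\item[$(ii)$] If $z$ is full, the Lyndon values at $z$ are algebraically independent over $\mathcal{C}$.
\end{itemize}
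\end{lemm}
\begin{proof}
$(i)$ By \eqref{class}, the Lyndon values of weight $n$ are linearly independent in $\cL_n$. The element $I^{\fm}(e_1)$ is nonzero, since its period is a logarithm of $1-z\ne1$. By \eqref{indec}, the map $I^{\fm}$ is therefore injective on the polynomial algebra spanned by the words not beginning with $e_0$.

$(ii)$ A relation involves finitely many logarithms, which lie in $\cH_1(R)$ for $R$ large enough. The motivic multiple zeta values lie in $\cH(\Z)$, which is generated by $(2\pi i)^{\fm}$ and by lifts of bases of the $\cL_n(\Z)$. Consider these lifts, a basis of $\cH_1(R)$, and the Lyndon values. As $z$ is full, the Lyndon values of weight $n$ are linearly independent in $\cL_n/\cL_n(\Z)=\fn_n^{\vee}$. So \eqref{indec} applies to the whole family.
\end{proof}

\subsection{Real periods}

For $n\ge2$, Zagier's single-valued polylogarithm \cite{Za1} is
\[
P_n(t)=\mathfrak{R}_n\Bigl(\sum_{j=0}^{n-1}\frac{2^jB_j}{j!}\log^j|t|\;\Li_{n-j}(t)\Bigr).
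\]
Here the $B_j$ are the Bernoulli numbers, with $B_1=-\frac12$, and $\mathfrak{R}_n$ is the real part for $n$ odd and the imaginary part for $n$ even. The function $P_n$ is continuous on $\mathbb{P}^1(\C)$, and $P_n(\bar t)=(-1)^{n-1}P_n(t)$. The Bloch--Wigner function $P_2$ is positive on the upper half-plane and satisfies $P_2(1-t)=-P_2(t)$. Differentiating the definition gives
\begin{equation}\label{dP3}
dP_3(t)=-P_2(t)\,d\arg t+\tfrac13\log|t|\,\bigl(\log|1-t|\;d\log|t|-\log|t|\;d\log|1-t|\bigr).
\end{equation}

We use the following result of Beilinson and Deligne \cite{BD}. For each embedding $\iota:K\to\C$, the real Hodge realization along $\iota$ defines a $\Q$-linear map $p_\iota:\cL_n\to\mathbb{R}$, and
\begin{equation}\label{reg}
p_\iota\bigl(\Li_n^{\fl}(x)\bigr)=P_n(\iota x)\qquad(x,\,1-x\in R^{\times}).
\end{equation}
The Hodge realization of a motive over $\Q$ does not depend on $\iota$. This gives a necessary condition for descent:
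\begin{equation}\label{desc}
\text{\emph{If $\lambda\in\cL_n$ vanishes on $\fn_n$, then $p_\iota(\lambda)$ is independent of $\iota$.}}
\end{equation}

\section{Results}

Write $\phi=\frac{1+\sqrt5}{2}$. Let $E$ be the union of the orbits of $-1$, $e^{\pi i/3}$ and $\phi$. Let $E'$ be the union of $E$ and the orbits of $i$ and $e^{2\pi i/3}$:
\begin{align*}
E&=\Bigl\{-1,\,2,\,\tfrac12\Bigr\}\cup\Bigl\{\tfrac{1\pm\sqrt{-3}}{2}\Bigr\}\cup\Bigl\{\pm\phi,\,\pm\phi^{-1},\,\phi^{2},\,\phi^{-2}\Bigr\},\\
E'&=E\cup\Bigl\{\pm i,\,1\pm i,\,\tfrac{1\pm i}{2}\Bigr\}\cup\Bigl\{\tfrac{-1\pm\sqrt{-3}}{2},\,\tfrac{3\pm\sqrt{-3}}{2},\,\tfrac{3\pm\sqrt{-3}}{6}\Bigr\}.
\end{align*}
They have $11$ and $23$ elements. Below, $z\ne0,1$ is any algebraic number, and the path from $0$ to $z$ is arbitrary.

\subsection{Independence}

\begin{theo}\label{A}
The motivic values $\Li^{\fm}_{\mathbf{k}}(z)$, where $\mathbf{k}$ runs over all indices, are linearly independent over $\Q$ if and only if $z\notin E$.
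\end{theo}

\begin{theo}\label{B}
The following are equivalent:
\begin{itemize}
\item[$(i)$] $z\notin E'$;
\item[$(ii)$] $z$ is full;
\item[$(iii)$] the Lyndon values at $z$ are algebraically independent over $\mathcal{C}$;
\item[$(iv)$] $\Li_2^{\fm}(z)$, $\Li_3^{\fm}(z)$ and $\Li_{1,2}^{\fm}(z)$ are algebraically independent over $\mathcal{C}$.
\end{itemize}
\end{theo}

\noindent\texttt{Example:} Let $z_m$ be the root of $z^m+z=1$ in $(0,1)$. The $\Li^{\fm}_{\mathbf{k}}(z_m)$ are dependent for $m=1,2$, where $z_m=\frac12,\,\phi^{-1}$. They are independent for every $m\ge3$.

\medskip
\noindent\texttt{Nota Bene:} By the period map, the complex values $\Li_{\mathbf{k}}(z)$ are linearly dependent at the eleven points of $E$. Their independence over $\overline{\Q}$ at every other algebraic point follows from Theorem \ref{A} together with the period conjecture for mixed Tate motives over number fields. A proof of that conjecture has been announced \cite{Go}; we do not use it.

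\subsection{Galois groups}

Deligne \cite{De} proved that the fundamental groupoid of $X$ generates a whole category $\MT(R)$ when $z$ is a root of unity of order $2,3,4$ or $6$. Up to symmetry, at most one other point can have this property.

\begin{coro}\label{gen}
If the motivic fundamental groupoid of $X$ based at $0,1,z$ generates a category $\MT(R)$, then $z\in E'$.
\end{coro}

We also obtain an open image theorem.

\begin{coro}\label{ell}
Let $z\notin E'$ and let $\ell$ be a prime. Let $\pi$ be the quotient of the pro-$\ell$ fundamental group of $(X_{\overline{\Q}},z)$ by a term of its lower central series. Then the image of $\mathrm{Gal}(\overline{\Q}/\Q(z))$ in $\mathrm{Aut}(\pi)$ contains the conjugations by an open subgroup of $[\pi,\pi]$.
\end{coro}

\subsection{What remains}

At the six golden points we only prove that relations exist. Their exact number is the subject of Broadhurst's conjecture \cite{Bro}, which we do not address. We also leave open the exceptional set for a line with more than three punctures.

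\section{Non-cyclotomic points}

\paragraph{\texttt{Contents}:} In this section $z\notin E$, and $z^a(1-z)^b$ is a root of unity for some integers $a,b\ge1$. We prove that $z$ is full.

\subsection{A lemniscate}

All the conjugates of $z$ lie on the curve
\[
C=\bigl\{t\in\C:\ |t|^a\,|1-t|^b=1\bigr\}.
\]
Let $C^+$ be the part of $C$ in the closed upper half-plane, and put
\[
\rho(t)=a\,P_3(t)-b\,P_3(1-t).
\]

\begin{lemm}\label{curve}
The curve $C$ has exactly two real points, one negative and one greater than $1$. The function $\rho$ is injective on $C^+$.
\end{lemm}
\begin{proof}
A point of the closed upper half-plane is determined by $r=|t|$ and $r'=|1-t|$, subject to $|r-r'|\le1\le r+r'$. It is real exactly when one of these inequalities is an equality. On $C$ we have $r'=r^{-a/b}$. Hence $r+r'>1$, and $r-r'$ increases strictly from $-\infty$ to $+\infty$ with $r$. So $C^+$ is an arc parametrized by $r$. Its ends, where $r-r'=-1$ and $r-r'=1$, are a negative point and a point greater than $1$. Its interior is a smooth curve in the open upper half-plane.

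Along $C$, the functions $\log|t|$ and $\log|1-t|$ are proportional. So the second term of \eqref{dP3} vanishes, both for $t$ and for $1-t$. With $f(t)=t^a(1-t)^b$ we get, along $C$,
\[
d\rho=-P_2(t)\,\bigl(a\,d\arg t+b\,d\arg(1-t)\bigr)=-P_2(t)\;d\arg f .
\]
On $C$ we have $d\log f=i\,d\arg f$. The only zero of the holomorphic form $d\log f$ is the real point $a/(a+b)$. Thus $d\arg f$ does not vanish on the interior of $C^+$, where moreover $P_2>0$. It follows that $\rho$ is strictly monotone on the interior, and by continuity on all of $C^+$.
\end{proof}

\begin{lemm}\label{conj}
The number $z$ has a non-real conjugate, and $\rho$ is not constant on the set of conjugates of $z$.
\end{lemm}
\begin{proof}
The number $z$ is a root of $t^a(1-t)^b-\eta$, with $\eta$ a root of unity. So $z$ is an algebraic integer, and both $z$ and $1-z$ are units. In particular $z\notin\Q$.

Suppose that all conjugates are real. By Lemma \ref{curve} there are two, one negative and one greater than $1$. Then $z$ and $1-z$ have norm $-1$, so the minimal polynomial of $z$ is $t^2-t-1$. This gives $z\in E$, which is excluded.

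Suppose that $\rho$ is constant on the conjugates. By Lemma \ref{curve} only one conjugate lies in $C^+$, so $\Q(z)$ is imaginary quadratic. Its units have modulus $1$. Hence $|z|=|1-z|=1$, and again $z\in E$.
\end{proof}

\subsection{Weights one, two and three}

Put $v=b\,e_0-a\,e_1$, $\fa=\fa(v)$ and $\fk=\fk(z)$. The numbers $z$ and $1-z$ are not both roots of unity, as $z\ne e^{\pm\pi i/3}$. Since $a\,\tau(z)+b\,\tau(1-z)=0$ for all $\tau\in\fu_1$, formula \eqref{wt1} gives
\[
\fk_1=\Q v,\qquad\text{hence}\qquad\fk\subset\fa .
\]

\begin{lemm}\label{low}
We have $\fk_2=\ff_2$ and $\fk_3=\ff_3$.
\end{lemm}
\begin{proof}
At a non-real conjugate of $z$ the function $P_2$ is nonzero, so $\Li_2^{\fl}(z)\neq0$ by \eqref{reg}.\footnote{This step, with the first half of Lemma \ref{conj}, is the classical study of the torsion elements $[z]$ of the Bloch group; see \cite{Za2}.} As $\fn_2=\fu_2$ and $\dim\ff_2=1$, we get $\fk_2=\ff_2$.

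It follows that $\fk_3$ contains $u=[v,[e_0,e_1]]$, which satisfies
\[
\langle u,e_1e_0e_0\rangle=b,\qquad\langle u,e_0e_1e_1\rangle=a .
\]
Suppose that $\fk_3\ne\ff_3$. Since $\dim\ff_3=2$, this means $\fk_3=\Q u$. By \eqref{class} and \eqref{sym}, for $\tau\in\fn_3$,
\[
\Li_3^{\fl}(z)(\tau)=-\langle h_z(\tau),e_1e_0e_0\rangle,\qquad
\Li_3^{\fl}(1-z)(\tau)=-\langle h_z(\tau),e_0e_1e_1\rangle .
\]
So $a\,\Li_3^{\fl}(z)-b\,\Li_3^{\fl}(1-z)$ vanishes on $\fn_3$. By \eqref{reg} and \eqref{desc}, $\rho(\iota z)$ is independent of $\iota$. This contradicts Lemma \ref{conj}.
\end{proof}

\subsection{The action of $\zeta(3)$}

Since $\zeta^{\fl}(3)\ne0$, by \eqref{wt3} there is $\sigma\in\fu_3$ with
\[
\varphi(\sigma)=\bigl[e_0+e_1,[e_0,e_1]\bigr].
\]
Recall that $\fa$ is freely generated by the elements $v_n=(\ad e_0)^{n-1}v$.

\begin{lemm}\label{shift}
For every $n\ge1$,\footnote{The factor $b(a+b)$ reflects the $\zeta(3)$ term of the beta function, which governs the Galois action on $\ff'/\ff''$, as in Ihara's work \cite{Ih}.}
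\[
D_\sigma v_n\equiv-\frac{b(a+b)}{a^2}\;v_{n+3}\pmod{[\fa,\fa]} .
\]
\end{lemm}
\begin{proof}
We have $v_2=-a[e_0,e_1]$, so
\[
D_\sigma v=a\,[e_1,\varphi(\sigma)]=-\bigl[e_1,[e_0+e_1,v_2]\bigr].
\]
On $\fa/[\fa,\fa]$ the operator $\ad v$ is zero, so $\ad e_1=\frac ba\ad e_0$ there. This proves the case $n=1$. The general case follows, because $\ad e_0$ commutes with $D_\sigma$ and preserves $[\fa,\fa]$.
\end{proof}

\begin{prop}\label{noncyc}
We have $\fk=\fa$. In particular, $z$ is full.
\end{prop}
\begin{proof}
We prove $\fk_m=\fa_m$ by recursion on $m$. For $m\le3$ this has been done. Let $m\ge4$. As $\fk$ is a subalgebra, the recursion hypothesis gives $[\fa,\fa]_m\subset\fk$. It also gives $v_{m-3}\in\fk$, so by Lemma \ref{stable},
\[
D_\sigma v_{m-3}-[h_z(\sigma),v_{m-3}]\in\fk .
\]
The bracket lies in $[\fa,\fa]$, since $h_z(\sigma)\in\ff_3\subset\fa$. By Lemma \ref{shift}, $v_m\in\fk$. Finally, $\fa_m=\Q v_m\oplus[\fa,\fa]_m$.
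\end{proof}

\section{Roots of unity}

\paragraph{\texttt{Contents}:} Here $\xi$ is a root of unity of order $N\notin\{1,2,6\}$. This is the limiting case $b=0$ of Section 4, where the factor in Lemma \ref{shift} vanishes. The generators come from the classical polylogarithms instead.

\medskip
Since $|1-\xi|\ne1$, formula \eqref{wt1} gives $h_\xi(\fu_1)=\Q e_1$. Put $\fa=\fa(e_1)$, which is free on the $y_n=(\ad e_0)^{n-1}e_1$. The \emph{depth} is the degree in $e_1$, so $[\fa,\fa]$ is the part of depth at least $2$. For $\sigma\in\fu_n$, modulo depth at least $2$,
\begin{equation}\label{dep1}
h_\xi(\sigma)\equiv(-1)^n\,\Li_n^{\fl}(\xi)(\sigma)\;y_n,\qquad
\varphi(\sigma)\equiv(-1)^n\,\zeta^{\fl}(n)(\sigma)\;y_n ,
\end{equation}
where $\zeta^{\fl}(1)=0$. For $n$ even and $0<\theta<\pi$,
\begin{equation}\label{pos}
P_n(e^{i\theta})=\sum_{m\ge1}\frac{\sin m\theta}{m^n}
=\frac{\sin\theta}{(n-1)!}\int_0^\infty\frac{x^{n-1}e^{-x}}{|1-e^{i\theta-x}|^2}\,dx>0 .
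\end{equation}

\subsection{The orders $N\neq 1,2,3,4,6$}

\begin{prop}\label{cyc}
If $N\notin\{1,2,3,4,6\}$, then $\xi$ is full.
\end{prop}
\begin{proof}
Let $n\ge2$. We check that $P_n$ is not constant on the conjugates of $\xi$. For $n$ even, $P_n(\bar\xi)=-P_n(\xi)\ne0$ by \eqref{pos}. For $n$ odd, the derivative of $P_n(e^{i\theta})$ is $-P_{n-1}(e^{i\theta})$, so this function decreases strictly on $[0,\pi]$. As $\xi$ has degree at least $4$, two of its conjugates lie in the upper half-plane, and $P_n$ separates them.

By \eqref{reg} and \eqref{desc}, $\Li_n^{\fl}(\xi)$ does not vanish on $\fn_n$. By \eqref{dep1}, the graded subalgebra $\fk(\xi)$ of $\fa$ surjects onto $\fa/[\fa,\fa]$. Hence it equals $\fa$.
\end{proof}

\subsection{The orders $N=3,4$}

Let $p=3$ if $N=3$, and $p=2$ if $N=4$. The proof below is the $p$-adic argument of Deligne \cite{De}, given in dual form in \cite[Chapter 5]{Gl}. We check that it survives a change of base point.

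\begin{prop}\label{padic}
If $N\in\{3,4\}$, then $h_z(\fu)\supset\ff_{\ge2}$ for every $z$ in the orbit of $\xi$.
\end{prop}
\begin{proof}
The orbit consists of $\xi$, $\xi/(\xi-1)$, $1-\xi$, and the same three points with $\xi^{-1}$ in place of $\xi$. By \eqref{sym}, it is enough to show that both $h_\xi$ and $h_\xi-\varphi$ map $\fu$ onto $\fa$.

\medskip\noindent\emph{Depth one.}
The distribution and inversion relations for $\Li_n^{\fl}$ at roots of unity (\cite[\S6]{DG}, \cite[\S5.2.1]{Gl}) give $\zeta^{\fl}(n)=\mu_n\Li_n^{\fl}(\xi)$. Here $\mu_n=0$ if $n=1$ or $n$ is even, and for odd $n\ge3$,
\[
\mu_n=\frac{2\cdot3^{n-1}}{1-3^{n-1}}\quad(N=3),\qquad
\mu_n=\frac{2^{2n-1}}{1-2^{n-1}}\quad(N=4).
\]
In all cases $\mu_n\in p\Z_{(p)}$. Moreover, $\Li_n^{\fl}(\xi)\ne0$ for all $n$. For $n=1$ this was seen above, for even $n$ it follows from \eqref{pos}, and for odd $n\ge3$ from $\zeta^{\fl}(n)\ne0$. By \eqref{dep1}, we can choose $\sigma_n\in\fu_n$ such that
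\[
h_\xi(\sigma_n)\equiv y_n,\qquad\varphi(\sigma_n)\equiv\mu_ny_n\qquad\text{modulo depth at least }2 .
\]

\noindent\emph{Higher depth.}
Let $\Lambda$ be the free Lie algebra over $\Z_{(p)}$ on the $y_n$. It is stable under $\ad e_0$. For a Lie monomial $M$ of length $r$, write $M(\sigma)$ and $M(y)$ for its values on the $\sigma_n$ and on the $y_n$.

\medskip\noindent\textsc{Claim:} \emph{The elements $h_\xi(M(\sigma))$ and $\varphi(M(\sigma))$ have depth at least $r$. Their parts of depth $r$ lie in $(-1)^{r-1}M(y)+p\Lambda$ and in $p\Lambda$ respectively.}

\medskip\noindent
For $r=1$ this is the choice of the $\sigma_n$. Suppose that it holds for $M$, of length $r$. We have
\[
D_{M(\sigma)}\,y_n=(\ad e_0)^{n-1}\bigl[\varphi(M(\sigma)),y_1\bigr].
\]
So the derivation $D_{M(\sigma)}$ raises the depth by at least $r$, and its part which raises the depth by exactly $r$ maps $\Lambda$ into $p\Lambda$. Now apply \eqref{cocycle}, for $h_\xi$ and for $\varphi$, to the bracket of two monomials which satisfy the claim. In the lowest depth the two derivation terms lie in $p\Lambda$, and only the last term can survive modulo $p$. The claim follows by recursion on $r$.

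Let $M$ run over the monomials of a Hall basis which have a given weight $n$. The $M(y)$ are a basis of $\Lambda_n$ over $\Z_{(p)}$ and of $\fa_n$ over $\Q$. For $\epsilon\in\{0,1\}$, express the elements $(h_\xi-\epsilon\varphi)(M(\sigma))$ in this basis. By the claim, the matrix is block triangular for the depth, and each diagonal block is congruent to $\pm\mathrm{Id}$ modulo $p$. Hence it is invertible.
\end{proof}

\section{Exceptional points, and end of the proofs}

\begin{prop}\label{full}
Every algebraic number $z\notin E'\cup\{0,1\}$ is full.
\end{prop}
\begin{proof}
If $z$ and $1-z$ are multiplicatively independent, \eqref{wt1} gives $\fk(z)\supset\ff_1$, so $\fk(z)=\ff$.

Otherwise $z^a(1-z)^b$ is a root of unity for some integers $(a,b)\ne(0,0)$. The divisor of $t^a(1-t)^b$ has multiplicities $a$, $b$, $c=-a-b$ at $0,1,\infty$. By Lemma \ref{stable} we may move $z$ in its orbit, which permutes $a,b,c$. We may also change all three signs.
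\begin{itemize}
\item[$\cdot$] If $abc\ne0$, two multiplicities have the same sign. So we may assume $a,b\ge1$, and Proposition \ref{noncyc} applies.
\item[$\cdot$] If $abc=0$, we may assume $b=0$, so that $z$ is a root of unity. Its order is not $1,2,3,4$ or $6$, since $z\notin E'\cup\{1\}$. Proposition \ref{cyc} applies.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{A}}]
Let $z\notin E$. Then $h_z(\fu)\supset\ff_{\ge2}$, by Proposition \ref{full} if $z\notin E'$ and by Proposition \ref{padic} if $z\in E'\setminus E$. Lemma \ref{crit}$(i)$ gives the independence.

Let $z\in E$. We may take for $R$ the ring in the table below, where the Hilbert series comes from \eqref{hilb}.
\begin{center}
\renewcommand{\arraystretch}{2.1}
\begin{tabular}{|c|c|c|c|c|c|c|}
\hline
Orbit of & $R$ & $\sum g_nt^n$ & Hilbert series of $\cH$ & $n$ & $\dim\cH_n$ & $2^{n-1}$\\ \hline
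$e^{\pi i/3}$ & $\Z[e^{\pi i/3}]$ & $\dfrac{t^2}{1-t}$ & $\dfrac{1}{1-t-t^2}$ & $3$ & $3$ & $4$\\ \hline
$-1$ & $\Z[\frac12]$ & $\dfrac{t}{1-t^2}$ & $\dfrac{1+t}{1-t-t^2}$ & $5$ & $13$ & $16$\\ \hline
$\phi$ & $\Z[\phi]$ & $t+\dfrac{2t^3}{1-t^2}$ & $\dfrac{1+t}{1-t-t^2-t^3}$ & $8$ & $125$ & $128$\\ \hline
\end{tabular}
\end{center}
In the weight $n$ indicated, the $2^{n-1}$ values lie in a space of smaller dimension.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{B}}]
Proposition \ref{full} is $(i)\Rightarrow(ii)$, Lemma \ref{crit} gives $(ii)\Rightarrow(iii)$, and $(iii)\Rightarrow(iv)$ is clear. It remains to show that $(iv)$ fails for $z\in E'$.

In the orbits of $-1$ and $\phi$, take $R=\Z[\frac12]$ or $\Z[\phi]$. Then $\fu_2=0$, so $\Li_2^{\fm}(z)$ is a polynomial in elements of $\cH_1$. Thus it lies in $\mathcal{C}$.

In the three other orbits, take $R=\Z[e^{\pi i/3}]$, $\Z[i,\frac12]$ or $\Z[e^{2\pi i/3},\frac13]$. Then $g_1\le1$ and $g_2=g_3=1$, so $\dim\cL_2=1$ and $\dim\cL_3\le2$. As $z$ is not real, $\Li_2^{\fl}(z)\ne0$ by \eqref{reg}. Hence $\cH_2\subset\mathcal{C}+\Q\,\Li_2^{\fm}(z)$. As $\zeta^{\fl}(3)\ne0$, some nontrivial rational combination of $\Li_3^{\fm}(z)$ and $\Li_{1,2}^{\fm}(z)$ lies in
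\[
\Q\,\zeta^{\fm}(3)+\cH_1\cH_2\subset\mathcal{C}\bigl[\Li_2^{\fm}(z)\bigr].\qedhere
\]
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{gen}}]
Suppose that the groupoid generates $\MT(R)$ and that $z\notin E'$. An element of $\fn$ killed by $h_z$ acts trivially on the groupoid, so it is zero. By \eqref{cocycle}, $-h_z$ is then an isomorphism of graded Lie algebras from $\fn$ onto $\fk(z)$.

Now $\fk(z)$ contains $\ff_{\ge2}$ and is nonzero in weight one. So it is $\ff$ or an ideal of codimension one, and it needs at most one generator in weight $9$. On the other hand, $\fu$ is the free product of $\fu(\Z)$ and of the free Lie algebra on a graded subspace $W\subset\fn$, with $W_1=\fu_1\ne0$. By Lazard elimination, $\fn$ is free on $\mathcal{U}\otimes W$, where $\mathcal{U}$ is the enveloping algebra of $\fu(\Z)$. As $\dim\mathcal{U}_8=2$, it needs at least two generators in weight $9$. This is a contradiction.
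\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{ell}}]
Take $K=\Q(z)$ and invert $\ell$ in $R$. The Galois group has Zariski dense image in the $\ell$-adic realization of $\mathbb{G}_m\ltimes U$ \cite{HM}. Let $\mathfrak{g}$ be the $\ell$-adic Lie algebra of its image in $\mathrm{Aut}(\pi)$. By Chevalley's theorem, $\mathfrak{g}$ has the same derived algebra as its algebraic hull. That derived algebra is the image of $\fu\otimes\Q_\ell$, because $\mathbb{G}_m$ acts on $\fu$ with nonzero weights.

An element $\tau\in\fn$ acts on the loops at $z$ by $-\ad h_z(\tau)$. Since $z$ is full, the image of $\fu$ contains all inner derivations by commutators, a property which does not depend on the fiber functor. So $\mathfrak{g}$ contains these derivations, which is the assertion.
\end{proof}

\end{document}
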